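\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathrm i}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{One extra dimension suffices for smooth local isometric embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $s_n=n(n+1)/2$ be the Janet--Cartan dimension. We prove that every point of every $C^\infty$ Riemannian $n$-manifold has a neighborhood that admits a $C^\infty$ isometric embedding into $\R^{s_n+1}$. Nothing is assumed about the curvature. To our knowledge, the best dimension previously available for general $n$ was $s_n+n-1$, while $s_n-1$ is impossible. We also prove that every smooth metric on a closed manifold that immerses in $\R^{n+1}$, such as a sphere or a torus, is induced by a smooth immersion into $\R^{s_n+11}$, and into $\R^{s_n+5}$ if $n\geq150$. The proofs adapt a device from the theory of Korn inequalities for shells, in which curvature is used to eliminate the normal displacement from the strain.
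\end{abstract}

\section{Introduction}
\label{sec:1}
A map $u$ from a Riemannian $n$-manifold $(M,g)$ to $\R^q$ is isometric if
\begin{equation}
\label{1.1}
du\cdot du=g.
\end{equation}
This is a system of $s_n=n(n+1)/2$ equations for $q$ unknowns. The theorem of Janet and Cartan [\ref{Jan},\ref{Car}] reads as follows: \textit{If $g$ is real analytic, then (\ref{1.1}) has analytic local solutions with $q=s_n$.} A generic smooth metric has no smooth local solutions with $q<s_n$ [\ref{GR}]. For smooth metrics and $q=s_n$, existence is known under nondegeneracy assumptions in dimensions $n\leq4$, see for instance [\ref{BGY},\ref{GY},\ref{NM}]. Higher dimensions are harder, because the characteristic variety of the linearized system becomes singular [\ref{BGY},\ref{HK}]. Some assumption is needed already for $n=2$: the recent preprint [\ref{O2}] constructs a smooth metric with no smooth local isometric immersion into $\R^3$.

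Results for arbitrary smooth metrics rest on Nash's implicit function theorem [\ref{N2}]. It applies to \emph{free} maps, whose first and second derivatives are linearly independent, and these exist only if $q\geq s_n+n$. Local solutions with $q=s_n+n$ were obtained by Greene [\ref{Gre}] and by Gromov and Rokhlin [\ref{GR}]. The dimension was lowered to $s_n+n-1$ by Poznyak [\ref{Poz}] for $n=2$ and by Gromov [\ref{G1}] in general. On closed manifolds, Gromov [\ref{G1}] reached $q=s_n+2n+3$ and G\"unther [\ref{Gun}] reached $q=s_n+\max(2n,n+5)$. For closed surfaces, immersions into $\R^4$ are obtained in the preprint [\ref{O1}]. Gromov has proposed that the theory should extend to the whole underdetermined range $q>s_n$, see [\ref{G1},\ref{G2}]. His approach is to invert the linearized operator by a differential operator, and De Leo [\ref{DL}] did this for suitable maps with $q$ down to about $s_n+n-\sqrt{n/2}$. A gap of order $n$ has thus remained in the most basic case: \textit{Does every smooth metric admit a smooth local isometric embedding as soon as (\ref{1.1}) is underdetermined, that is, for $q=s_n+1$?} We show that it does. We also show that on a large class of closed manifolds the excess $q-s_n$ can be bounded independently of $n$. For $n=2$ our existence results are contained in the works just cited.

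Our starting point is Harutyunyan's work [\ref{Har}] on the rigidity of curved shells in $\R^3$. The normal displacement enters the in-plane strain undifferentiated, multiplied by the curvature. In [\ref{Har}, Lemma~4.1] it is eliminated, and the remaining first order system for the tangential components is controlled by a multiplier $e^{\lambda z}$ with $\lambda$ large, where the curves $z=\mathrm{const}$ are not asymptotic. Sharpness is shown there by an Ansatz of Tovstik and Smirnov [\ref{TS}]. This is an oscillating normal displacement with very small strain, whose phase has to be constant along asymptotic curves. So in $\R^3$ a given phase allows either the elimination or the Ansatz. Our observation is that for $q>s_n$ \emph{the same phase allows both}. With a factor $e^{\I\lambda\phi}$ in place of the multiplier, the elimination solves the strain equation for oscillating data to any order in $1/\lambda$. The normal direction that it leaves unused carries an Ansatz whose strain vanishes to any order.

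The strategy of the proof is then as follows. We never invert the linearized operator on slowly varying data. A slowly varying positive defect of size $\delta$ in (\ref{1.1}) is absorbed by the quadratic term of a sum of Ans\"atze, as in Nash's $C^1$ construction [\ref{N1}]. The slowly varying errors are removed by iterating on the amplitudes, an idea of K\"all\'en [\ref{Kal}], and the oscillating errors by the elimination. Related uses of the elimination and of repeated integration by parts in a phase appear in [\ref{Jan},\ref{BGY}] and [\ref{CHI}] respectively. Since both kinds of error can be removed to any order, the frequencies may grow more slowly than every power of $1/\delta$, and the iteration converges in $C^\infty$. It can be started from explicit flat submanifolds. For the global result we compose a Nash--Kuiper immersion with a small flat torus, a device we take from Gromov [\ref{G3}].

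\section{Preliminaries}
\label{sec:2}
Throughout, $n\geq2$, $m=s_n-n=s_{n-1}$, and smooth means $C^\infty$. The manifold $(M,g)$ is complete and has no boundary. Norms of tensors and the connection $\nabla$ are those of $g$, and $\xi\odot\eta$ is the symmetrized tensor product. For maps $u,w$ with values in $\R^q$, we write $du\cdot dw$ for the symmetric tensor $\frac12(u_{,a}\cdot w_{,b}+u_{,b}\cdot w_{,a})$, and we extend this product bilinearly to complex values. The linear strain of a displacement $w$ of $u$ is
\begin{equation}
\label{2.1}
e_u(w)=du\cdot dw=\sym\nabla p-w\cdot\nabla^2u,\qquad p=w\cdot du.
\end{equation}

For a nonzero covector $\xi$ at $x$, consider the linear map
$$
T_{u,\xi}\colon T_xM\oplus S^2(\ker\xi)\to\R^q,\qquad (X,A)\mapsto du(X)+\nabla^2u(A).
$$
Its domain has dimension $n+m=s_n$. Let $\sigma_u(\xi)$ be the minimum of $|T_{u,\xi}|$ on the unit sphere, and put $\sigma_u^*(x)=\max_\xi\sigma_u(\xi)$. We call $\xi$ \emph{nonasymptotic} if $\sigma_u(\xi)>0$. For a surface in $\R^3$ this says that $\ker\xi$ is not an asymptotic direction.

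If $u$ is an immersion, let $U_x(u)$ be the space of its second fundamental forms $\nu\cdot\nabla^2u(x)$, where $\nu$ runs over the normal space. Then $\xi$ is nonasymptotic if and only if the restrictions of these forms to $\ker\xi$ give all quadratic forms on $\ker\xi$. Equivalently, the map $A\mapsto A\xi$ is injective on the annihilator of $U_x(u)$ in $S^2T_xM$. This map depends linearly on $\xi$. Hence the nonasymptotic covectors at $x$ are dense as soon as one exists.

Let $\Omega\subset M$ be open, and set $\Omega_\rho=\{x:\operatorname{dist}(x,M\setminus\Omega)>\rho\}$, so that $\Omega_\rho=M$ if $\Omega=M$. Given $B\geq1$ and an integer $k\geq2$, we consider smooth maps $u\colon\Omega\to\R^q$ under the following conditions.
\begin{itemize}
\item[(i)] The curvature tensor of $g$ on $M$ and $du$ on $\Omega$ are bounded, and so is each of their covariant derivatives.
\item[(ii)] Up to order $k$ the bounds in (i) are at most $B$, and the injectivity radius is at least $1/B$.
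\item[(iii)] $\sigma_u^*\geq1/B$ on $\Omega$.
\end{itemize}

For $\kappa\geq1$ put $\|f\|_{r,\kappa}=\max_{l\leq r}\kappa^{-l}\|f\|_{C^l}$. We write $f=O_\kappa(A)$ if $\|f\|_{r,\kappa}\leq C_rA$ for every $r$. Each constant may depend on $n,q,B,r$, on an order of expansion $N$, on finitely many of the bounds in (i), and on finitely many of the constants in the $O_\kappa$-hypotheses of the statement at hand. Constants never depend on $\kappa,\lambda,\delta$ or $A$. Bounds of this form multiply, a derivative costs a factor $\kappa$, and $O_\kappa(A)$ implies $O_\lambda(A)$ for $\lambda\geq\kappa$.

We also need the usual smoothing operators $S=S_{\kappa,N}$. They are obtained by convolving, in a uniformly locally finite atlas of normal coordinates, with a compactly supported kernel of unit mass whose moments of orders $1,\dots,N$ vanish. The value $Sf(x)$ depends only on $f$ in the ball of radius $1/\kappa$ about $x$, and
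\begin{equation}
\label{2.2}
\|Sf\|_{C^{a+b}}\leq C\kappa^b\|f\|_{C^a}\quad(b\geq0),\qquad
\|f-Sf\|_{C^a}\leq C\kappa^{-b}\|f\|_{C^{a+b}}\quad(0\leq b\leq N).
\end{equation}

\section{Main results}
\label{sec:3}
\begin{theorem}[Local embedding]
\label{th:3.1}
Every point of a smooth Riemannian $n$-manifold has a neighborhood that admits a smooth isometric embedding into $\R^{s_n+1}$.
\end{theorem}

Thus the least dimension that works locally for all smooth metrics is either $s_n$ or $s_n+1$. By [\ref{O2}] it is $s_n+1$ when $n=2$. We do not decide between the two values for $n\geq3$.

\begin{theorem}[Closed manifolds]
\label{th:3.2}
Let $M$ be a closed $n$-manifold that admits a smooth immersion into $\R^{n+d}$, $d\geq1$. Then every smooth metric on $M$ is induced by a smooth immersion into $\R^q$ in each of the following cases:
\begin{itemize}
\item[(a)] $d=1$ and $q=s_n+11$;
\item[(b)] $d=1$, $n\geq150$ and $q=s_n+5$;
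\item[(c)] $n$ is sufficiently large depending on $d$, and $q=s_n+3d+2$.
\end{itemize}
\end{theorem}

The case $d=1$ includes spheres, tori and all other stably parallelizable manifolds. For $n\geq12$ the dimension in (a) is too small for any free map to exist. We do not claim that the constants are optimal or that these immersions are injective. Both theorems follow from a perturbation result.

\begin{theorem}[Perturbation]
\label{th:3.3}
There is an integer $k=k(n)$ with the following property. For every $q>s_n$ and $B\geq1$ there is $\ve_*=\ve_*(n,q,B)>0$ such that, if $u\colon\Omega\to\R^q$ satisfies (i)--(iii) and
\begin{equation}
\label{3.1}
\|g-du\cdot du\|_{C^{80}(\Omega)}\leq\ve_*,
\end{equation}
then there is a smooth map $\tilde u\colon\Omega_1\to\R^q$ with $d\tilde u\cdot d\tilde u=g$.
\end{theorem}

\begin{remark}
Let $M$ be closed and $q>s_n$, and let $u\colon M\to\R^q$ have a nonasymptotic covector at each point. Then every smooth metric sufficiently $C^\infty$-close to $du\cdot du$ is induced by a smooth immersion into $\R^q$. Indeed, (i)--(iii) hold with a single $B$ for all such metrics.
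\end{remark}

\section{Elimination of the normal components}
\label{sec:4}
In this section and the next, $q>s_n$ and $u$ satisfies (i)--(iii). We begin by fixing the phases, which stay the same throughout the iteration.

\begin{lemma}
\label{lem:4.1}
There are constants $\ve,c>0$, balls $D_\alpha\subset\Omega$ each meeting at most $1/c$ others, unit vectors $\nu_\alpha^0\in\R^q$, smooth functions $\phi_\alpha$ on $D_\alpha$ and $\chi_\alpha$ on $\Omega_{1/2}$ with $\operatorname{supp}\chi_\alpha\subset D_\alpha$, and smooth fields $\gamma_\alpha$ of linear functionals on symmetric tensors, such that $\chi_\alpha,d\phi_\alpha,\gamma_\alpha=O_1(1)$ and the following hold at each point of $\Omega_{1/2}$.
\begin{itemize}
\item[(a)] Every symmetric tensor $h$ equals $\sum_\alpha\chi_\alpha^2\gamma_\alpha(h)\,d\phi_\alpha\odot d\phi_\alpha$. If $|h-g|\leq5\ve$, then $\gamma_\alpha(h)\geq c$.
\item[(b)] Let $\|dv-du\|_{C^1}\leq5\ve$, and let $\psi$ be one of $\phi_\alpha$, $2\phi_\alpha$, or $\phi_\alpha\pm\phi_\beta$ with $\alpha\neq\beta$. Then $|d\psi|\geq c$ and $\sigma_v(d\psi)\geq c$ wherever $\psi$ is defined.
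\item[(c)] For such $v$, the projection of $\nu_\alpha^0$ onto the orthogonal complement of the range of $T_{v,d\phi_\alpha}$ has length at least $1/2$ on $D_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose covectors $\zeta_1,\dots,\zeta_{s_n}$ on $\R^n$ whose squares form a basis of the symmetric tensors and add up to the identity. Any basis of squares has this property after a linear change of variables. In orthonormal frames, the pairs $(du,\nabla^2u)$ allowed by (ii) and (iii) form a compact set. For each such pair, density gives nonasymptotic covectors $\xi_a$ so close to $\zeta_a$ that the identity has coefficients in $[1/2,2]$ in the basis $\xi_a\odot\xi_a$. The same $\xi_a$ serve all nearby pairs. By compactness we may therefore assume $\sigma_u(\xi_a)\geq c_0$, with $c_0=c_0(n,q,B)>0$.

Cover $\Omega_{1/2}$ by balls of a small radius $\rho$, such that the doubled balls lie in $\Omega$ and each meets a bounded number of the others. Take a subordinate partition of unity by squares. On each doubled ball take the $s_n$ functions that are linear in normal coordinates and have differentials $\xi_a$ at the center. Let $\alpha$ run over the pairs (ball, $a$), and let $\chi_\alpha$ be the cutoff of the ball. Let $\gamma_\alpha(h)$ be the coefficients of $h$ in the basis formed by the squared differentials of that ball. Since $q>s_n$, we can choose $\nu_\alpha^0$ orthogonal to the range of $T_{u,d\phi_\alpha}$ at the center. For small $\rho$ and $\ve$ we obtain (a) and (c), and also $\sigma_v(\xi)\geq c_0/2$ whenever $\pm\xi$ makes a sufficiently small angle with $d\phi_\alpha$.

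It remains to treat sums and differences. Color the indices with boundedly many positive integers $c(\alpha)$, so that distinct indices whose balls meet have different colors. Multiply $\phi_\alpha$ by $K^{c(\alpha)}$ and $\gamma_\alpha$ by $K^{-2c(\alpha)}$. For a large constant $K$, the direction of $d\phi_\alpha\pm d\phi_\beta$ is close to that of its longer summand. This gives (b).
\end{proof}

From now on $v$ denotes a map on an open subset of $\Omega_{1/2}$ such that
\begin{equation}
\label{4.1}
\|dv-du\|_{C^1}\leq5\ve,\qquad dv,\ \nabla^2v=O_\kappa(1).
\end{equation}
Let $\nu_\alpha$ be the normalized projection in (c). It is a unit normal field of $v$, it is orthogonal to $\nabla^2v$ restricted to $\ker d\phi_\alpha$, and $\nu_\alpha=O_\kappa(1)$.

The next lemma is the key step. For $b=0$ it solves the strain equation with an oscillating right hand side. For $f=0$ it gives the Ansatz.

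\begin{lemma}
\label{lem:4.2}
Let $N\geq1$ and $\lambda\geq\kappa$, and let $\psi$ be a phase from Lemma~\ref{lem:4.1}(b). There is a linear differential operator $W_\psi(f,b)$ with values in $\mathbb C^q$, acting on complex symmetric tensors $f$ and functions $b$, where $b=0$ unless $\psi=\phi_\alpha$, with the following properties. If $f,b=O_\kappa(A)$, then
\begin{gather}
\label{4.2}
W_\psi(f,b)=O_\kappa(A),\qquad W_{\phi_\alpha}(0,b)=b\nu_\alpha+O_\kappa(A\kappa/\lambda),\\
\label{4.3}
e^{-\I\lambda\psi}\,e_v\big(e^{\I\lambda\psi}W_\psi(f,b)\big)=f+O_\kappa\big(A(\kappa/\lambda)^N\big).
\end{gather}
\end{lemma}

\begin{proof}
Write $\xi=d\psi$, $H=\ker\xi$ and $T=T_{v,\xi}$. For a covector $p$ and a symmetric form $\Theta$ on $H$, put $E(p,\Theta)=T(T^*T)^{-1}(p,\Theta)$. Then
$$
E\cdot dv=p,\qquad (E\cdot\nabla^2v)|_H=\Theta.
$$
By Lemma~\ref{lem:4.1}(b) and (\ref{4.1}), the coefficients of $E$ are $O_\kappa(1)$. With a $1$-form $p$ still to be chosen, set
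\begin{equation}
\label{4.4}
W=E\big(p,(\sym\nabla p-f)|_H\big)+b\nu_\alpha.
\end{equation}
Then $W\cdot dv=p$, and (\ref{2.1}) gives
$$
e^{-\I\lambda\psi}e_v(e^{\I\lambda\psi}W)-f=\I\lambda\,\xi\odot p+\big(\sym\nabla p-W\cdot\nabla^2v-f\big).
$$
By construction, the tensor in parentheses vanishes on $H\times H$. It therefore equals $\xi\odot(Pp-\eta)$, where $P$ is a first order linear differential operator on $1$-forms and $\eta$ depends linearly and algebraically on $(f,b)$. The coefficients of $P$ and $\eta$ are $O_\kappa(1)$ and do not involve $\lambda$.

The normal components have now been eliminated, and what remains is the equation $(\I\lambda+P)p=\eta$. Take
$$
p=\sum_{l=0}^{N-1}(\I\lambda)^{-l-1}(-P)^l\eta,\qquad\text{so that}\qquad
(\I\lambda+P)p-\eta=-(\I\lambda)^{-N}(-P)^N\eta.
$$
Since $P^l\eta=O_\kappa(A\kappa^l)$, we get (\ref{4.3}). We also get $p=O_\kappa(A/\lambda)$ and $\nabla p=O_\kappa(A\kappa/\lambda)$. Inserting these bounds in (\ref{4.4}) gives (\ref{4.2}).
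\end{proof}

\section{From approximate to exact isometries}
\label{sec:5}
We first show how to add a small positive tensor to the induced metric.

\begin{lemma}
\label{lem:5.1}
Let $v$ satisfy (\ref{4.1}), and let $h=O_\kappa(1)$ be a symmetric tensor with $|h-g|\leq4\ve$. For each $N\geq1$ there is a constant $c_N\in(0,1)$ such that, if $\kappa/\lambda\leq c_N$ and $0<\sqrt\delta\,\lambda\leq1$, then there is a smooth real displacement $w$ with
\begin{gather}
\label{5.1}
w=O_\lambda(\sqrt\delta/\lambda),\\
\label{5.2}
\mathcal R:=2e_v(w)+dw\cdot dw-\delta h=O_\lambda\big(\sqrt\delta\,(\kappa/\lambda)^N+\delta^{3/2}\lambda\big).
\end{gather}
\end{lemma}

\begin{proof}
Put $\theta=\kappa/\lambda$, and note that $e^{\I\lambda\psi}=O_\lambda(1)$ for all our phases. Every sum below has boundedly many nonzero terms at each point.

\textbf{Step 1: The leading term.} Let $\tilde h=O_\kappa(1)$ satisfy $|\tilde h-g|\leq5\ve$. Define
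$$
b_\alpha=\chi_\alpha\sqrt{2\gamma_\alpha(\tilde h)},\qquad W_\alpha=W_{\phi_\alpha}(0,b_\alpha),\qquad
w'=\frac{\sqrt\delta}{\lambda}\sum_\alpha\RE\big(e^{\I\lambda\phi_\alpha}W_\alpha\big).
$$
Lemma~\ref{lem:4.2} gives $w'=O_\lambda(\sqrt\delta/\lambda)$ and $e_v(w')=O_\lambda(\sqrt\delta\,\theta^N)$. Moreover $dw'=\sqrt\delta\sum_\alpha\RE(e^{\I\lambda\phi_\alpha}Z_\alpha)$, where
$$
Z_\alpha=\I W_\alpha\otimes d\phi_\alpha+\lambda^{-1}dW_\alpha=\I b_\alpha\nu_\alpha\otimes d\phi_\alpha+Z'_\alpha(b_\alpha).
$$
The operator $Z'_\alpha$ is linear, and by (\ref{4.2}) it sends $O_\kappa(A)$ to $O_\kappa(A\theta)$. Expanding the square, we obtain
\begin{equation}
\label{5.3}
dw'\cdot dw'=\frac\delta2\sum_\alpha Z_\alpha\cdot\overline{Z_\alpha}+\delta\sum_\psi\RE\big(e^{\I\lambda\psi}f_\psi\big).
\end{equation}
Here $\psi$ runs over the phases $2\phi_\alpha$ and $\phi_\alpha\pm\phi_\beta$, and each $f_\psi=O_\kappa(1)$ is supported in the intersection of the supports of the corresponding cutoffs.

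\textbf{Step 2: The slowly varying error.} By Lemma~\ref{lem:4.1}(a),
$$
\frac12\sum_\alpha Z_\alpha\cdot\overline{Z_\alpha}=\tilde h+\mathcal E(\tilde h),\qquad \mathcal E(\tilde h)=O_\kappa(\theta).
$$
Each term of $\mathcal E$ is bilinear in $b_\alpha$ and contains a factor $Z'_\alpha$. The square roots are taken where $\gamma_\alpha\geq c$. Hence, for two tensors $\tilde h_1,\tilde h_2$ as in Step 1,
$$
\tilde h_1-\tilde h_2=O_\kappa(A)\quad\Longrightarrow\quad\mathcal E(\tilde h_1)-\mathcal E(\tilde h_2)=O_\kappa(A\theta).
$$
Define $h^{(0)}=h$ and $h^{(l+1)}=h-\mathcal E(h^{(l)})$ for $l\leq N$. If $c_N$ is small, induction shows that these tensors are $O_\kappa(1)$, that they stay within $5\ve$ of $g$, and that $h^{(l+1)}-h^{(l)}=O_\kappa(\theta^{l+1})$. We choose $\tilde h=h^{(N)}$. Then
$$
\tilde h+\mathcal E(\tilde h)-h=h^{(N)}-h^{(N+1)}=O_\kappa(\theta^N).
$$

\textbf{Step 3: The oscillating error.} Put
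$$
w''=-\frac\delta2\sum_\psi\RE\big(e^{\I\lambda\psi}W_\psi(f_\psi,0)\big),\qquad w=w'+w''.
$$
By Lemma~\ref{lem:4.2}, $w''=O_\lambda(\delta)$, and $2e_v(w'')$ cancels the last sum in (\ref{5.3}) up to $O_\lambda(\delta\theta^N)$. The only terms of $\mathcal R$ not yet estimated are
$$
2dw'\cdot dw''+dw''\cdot dw''=O_\lambda(\delta^{3/2}\lambda+\delta^2\lambda^2).
$$
Since $\sqrt\delta\,\lambda\leq1$, both (\ref{5.1}) and (\ref{5.2}) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.3}]
\textbf{Step 1: The scheme.} For a small $\delta_0$ to be fixed later, let
$$
u_0=\sqrt{1-\delta_0}\,u,\qquad\lambda_0=1,\qquad\delta_{j+1}=\delta_j^{5/4}.
$$
We construct maps $u_j=u_0+z_j$, and we define tensors $f_j$ by
\begin{equation}
\label{5.4}
g-du_j\cdot du_j=\delta_j(g+f_j).
\end{equation}
Stage $j$ uses an integer $N_j\geq80$ and the frequencies $\kappa_j=\lambda_j\delta_j^{-1/N_j}$ and $\lambda_{j+1}=\lambda_j\delta_j^{-2/N_j}$. Thus
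\begin{equation}
\label{5.5}
\frac{\log\lambda_{j+1}}{\log(1/\delta_j)}=\sum_{l=0}^j\frac2{N_l}\Big(\frac45\Big)^{j-l}\leq\frac18.
\end{equation}
We start on $\Omega_{1/2}$, and the smoothing at stage $j$ removes a layer of width $1/\kappa_j$ from the domain. We shall have $\delta_j^{1/N_j}\leq1/4$. Then $\sum_j1/\kappa_j<1/2$, so all the domains contain $\Omega_1$. With norms taken on the current domain, put
$$
X_j(r)=\|f_j\|_{r,\lambda_j},\qquad Y_j(r)=\max_{l\leq r}\lambda_j^{-l}\|z_j\|_{C^{l+2}}.
$$
These quantities are finite for $j=0$ by (i). Call the index $j$ \emph{$N$-admissible} if
\begin{equation}
\label{5.6}
\delta_j\leq\bar\delta_N,\qquad X_j(N)\leq\ve,\qquad\|z_j\|_{C^2}\leq\ve-\delta_j^{1/4},\qquad Y_j(N)\leq\delta_j^{-1/16}.
\end{equation}
The number $\bar\delta_N\leq4^{-N}$ will be subject to finitely many smallness conditions, which involve only constants with $r\leq N$. We also require $\|du_0-du\|_{C^1}\leq\ve$, which holds for small $\delta_0$.

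\textbf{Step 2: One stage.} Let $j$ be $N$-admissible and take $N_j=N$. Write $\delta=\delta_j$, $\kappa=\kappa_j$, $\lambda=\lambda_{j+1}$ and $S=S_{\kappa,N}$. For $r\geq N$ and $l\leq r$, apply (\ref{2.2}) with $b=\min(N,r-l)$. Since
$$
\lambda^{-l}\kappa^{-b}\lambda_j^{l+b}\leq(\lambda_j/\kappa)^{l+b}\leq(\lambda_j/\kappa)^N=\delta,
$$
we find
\begin{equation}
\label{5.7}
\|f_j-Sf_j\|_{r,\lambda}\leq C\delta X_j(r),\qquad
\max_{l\leq r}\lambda^{-l}\|z_j-Sz_j\|_{C^{l+2}}\leq C\delta Y_j(r).
\end{equation}
Set
$$
v=u_0+Sz_j,\qquad h=(1-\delta^{1/4})g+Sf_j.
$$
Because $\|z_j\|_{C^2}\le\ve$ and $\|f_j\|_{C^0}\leq\ve$, the first estimate in (\ref{2.2}) gives $dv,\nabla^2v,h=O_\kappa(1)$ with constants independent of $j$. If $\bar\delta_N$ is small, then (\ref{5.6}) and (\ref{5.7}) give $\|dv-du\|_{C^1}\leq5\ve$ and $|h-g|\leq4\ve$. Also $\kappa/\lambda=\delta^{1/N}\leq c_N$, and $\sqrt\delta\,\lambda\leq\delta^{3/8}$ by (\ref{5.5}). So Lemma~\ref{lem:5.1} applies. It yields a displacement $w_j$ with
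\begin{equation}
\label{5.8}
w_j=O_\lambda(\sqrt\delta/\lambda),\qquad\mathcal R=O_\lambda(\delta^{11/8}).
\end{equation}
Let $u_{j+1}=u_j+w_j$. Expanding $du_{j+1}\cdot du_{j+1}$ and using (\ref{5.2}) and (\ref{5.4}), we get
$$
\delta^{5/4}f_{j+1}=\delta(f_j-Sf_j)-\mathcal R-2\,d(z_j-Sz_j)\cdot dw_j.
$$
It follows from (\ref{5.7}) and (\ref{5.8}) that, for every $r\geq N$,
\begin{equation}
\label{5.9}
\begin{aligned}
X_{j+1}(r)&\leq C_{r,N}\,\delta^{1/8}\big(1+X_j(r)+Y_j(r)\big),\\
Y_{j+1}(r)&\leq Y_j(r)+C_{r,N}\,\delta^{3/8},
\end{aligned}
\end{equation}
and that $\|w_j\|_{C^2}\leq C_N\delta^{3/8}$. For $r=N$ and small $\bar\delta_N$, this gives
\begin{gather*}
X_{j+1}(N)\leq C_N\delta^{1/16}\leq\ve,\qquad Y_{j+1}(N)\leq\delta^{-1/16}+1\leq\delta^{-5/64},\\
\|z_{j+1}\|_{C^2}\leq\ve-\delta^{1/4}+C_N\delta^{3/8}\leq\ve-\delta^{5/16}.
\end{gather*}
Hence $j+1$ is $N$-admissible. By (\ref{5.8}), we may also take $\bar\delta_N$ so small that
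\begin{equation}
\label{5.10}
\|w_j\|_{C^r}\leq\delta_j^{3/8}\lambda_{j+1}^r\qquad\text{for }r\leq N_j.
\end{equation}

\textbf{Step 3: Starting the iteration.} We have $z_0=0$ and $f_0=\delta_0^{-1}(1-\delta_0)(g-du\cdot du)$. Fix $\delta_0\leq\min(\bar\delta_{80},\ve^4,\ve/B)$ and put $\ve_*=\ve\delta_0$. By (\ref{3.1}), the index $0$ is $80$-admissible. The numbers $\ve$ and $\bar\delta_{80}$ involve the bounds in (i) only up to some finite order, which we take as $k$. Thus $\ve_*$ depends only on $n,q$ and $B$.

\textbf{Step 4: Raising the order.} Suppose that the same order $N$ were used at all stages from some point on. Then (\ref{5.9}) with $r=N+1$ would show that $Y_j(N+1)$ is bounded and that $X_j(N+1)\to0$. Some index would therefore be $(N+1)$-admissible. We pass to the order $N+1$ at the first such index, and repeat. In this way $N_j\to\infty$, and the left hand side of (\ref{5.5}) tends to zero. For each fixed $r$, (\ref{5.10}) then gives $\|w_j\|_{C^r}\leq\delta_j^{1/4}$ for all large $j$. So $u_j$ converges on $\Omega_1$, with all derivatives, to a smooth map $\tilde u$. By (\ref{5.4}) and (\ref{5.6}), $d\tilde u\cdot d\tilde u=g$.
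\end{proof}

\section{The flat Ans\"atze}
\label{sec:6}
It remains to construct maps to which Theorem~\ref{th:3.3} applies. For $0\neq\omega\in\R^L$, define $\beta_\omega\colon\R^L\to\R^{L+1}$ by
$$
\beta_\omega(z)=\Big(z+\frac{\sin(\omega\cdot z)-\omega\cdot z}{|\omega|^2}\,\omega,\ \frac{\cos(\omega\cdot z)}{|\omega|}\Big).
$$
This map rolls $\R^L$ isometrically onto a circular cylinder, whose second fundamental form is a nonzero multiple of $\omega\odot\omega$. For any immersion $F$ into $\R^L$, the normal space of $\beta_\omega\circ F$ is spanned by the images of the normals of $F$ and by the normal of the cylinder. Hence $\beta_\omega\circ F$ induces the same metric as $F$, and
\begin{equation}
\label{6.1}
U_x(\beta_\omega\circ F)=U_x(F)+\R\,\ell\odot\ell,\qquad\ell=\omega\cdot dF(x).
\end{equation}
As $\omega$ ranges over $\R^L$, the covector $\ell$ takes every value.

\begin{proof}[Proof of Theorem~\ref{th:3.1}]
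Choose covectors $\ell_1,\dots,\ell_m$ on $\R^n$ whose squares restrict to a basis of the quadratic forms on $\{x_n=0\}$. Starting from the identity of $\R^n$, roll $m$ times, so that (\ref{6.1}) at $x=0$ adds these squares one by one. We obtain an isometric immersion $u$ of Euclidean $\R^n$ into $\R^{s_n}\subset\R^{s_n+1}$ for which $dx_n$ is nonasymptotic near $0$. After replacing $u(x)$ by $Ru(x/R)$ with $R$ large, this holds on the closure of $\Omega=\{|x|<3\}$.

Write the given metric $g$ in coordinates centered at the given point, with $g(0)$ the identity. Using a fixed cutoff, let $g_\tau$ be a metric on $\R^n$ that has coefficients $g_{ab}(\tau x)$ for $|x|\leq4$ and is Euclidean for $|x|\geq5$. As $\tau\to0$, it tends to the Euclidean metric in $C^\infty$. So $(\R^n,g_\tau)$ and $u$ satisfy (i)--(iii) with a fixed $B$, and (\ref{3.1}) holds for small $\tau$. Theorem~\ref{th:3.3} gives a smooth isometric immersion $\tilde u$ of $g_\tau$ near $0$. Then $x\mapsto\tau\tilde u(x/\tau)$ is isometric for $g$, and it is an embedding near $0$.
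\end{proof}

For Theorem~\ref{th:3.2} we need a flat torus whose restriction to every affine $n$-plane has a nonasymptotic covector at every point. We find it by a dimension count. Let $J=m+t$ with $t\geq0$. Let $\mathcal B\subset(\R^n)^J$ consist of those $J$-tuples of covectors $(\ell_j)$ for which there is no hyperplane on which the squares $\ell_j\odot\ell_j$ span all quadratic forms. This is an algebraic set, and it is invariant under $GL(n)$.

\begin{lemma}
\label{lem:6.1}
If $r\geq1$ and $2r-2\leq n$, then
$$
\operatorname{codim}\mathcal B\geq\min\{r(t+1),\ s_{n-2r+2}-n+t+1\}.
$$
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the space of symmetric matrices $A$ with $A(\ell_j,\ell_j)=0$ for all $j$. A tuple lies in $\mathcal B$ exactly when, for every $\xi\neq0$, some nonzero $A\in\mathcal W$ has $A\xi=0$. All the sets whose dimensions we count are semialgebraic.

\textbf{The case where $\mathcal W$ contains a nonzero matrix of rank at most $2r-2$.} Up to scale, such matrices form a set of dimension $s_n-s_{n-2r+2}-1$. Each of them confines every $\ell_j$ to a set of codimension at least one. So these tuples have codimension at least
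$$
J-(s_n-s_{n-2r+2}-1)=s_{n-2r+2}-n+t+1.
$$

\textbf{The case where all nonzero matrices in $\mathcal W$ have rank at least $2r-1$.} Let $A_1,\dots,A_i\in\mathcal W$ be linearly independent, with $i\leq r$. The union of the kernels of the nonzero matrices in their span is a closed set of dimension at most
\begin{equation}
\label{6.2}
(i-1)+(n-2r+1)\leq n-r.
\end{equation}
We can pick a rational $\xi_{i+1}\neq0$ outside this union. For a tuple in $\mathcal B$ there is a nonzero $A_{i+1}\in\mathcal W$ with $A_{i+1}\xi_{i+1}=0$, and it lies outside the span. Starting from any rational $\xi_1\neq0$, we thus find independent $A_1,\dots,A_r\in\mathcal W$ and rational $\xi_i\neq0$ with $A_i\xi_i=0$.

The common zero set of these $r$ quadratic forms has dimension at most $n-r$. Indeed, where their gradients are independent it is a manifold of that dimension, and the remaining points are covered by (\ref{6.2}). For fixed $\xi_i$, each $A_i$ has $m-1$ parameters up to scale. Hence the tuples in question lie in countably many sets of dimension at most
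$$
r(m-1)+J(n-r)=Jn-r(t+1).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.2}]
Write $L=n+d$. Let $\mathcal P$ be the product of the torus $\R^L/2\pi\mathbb Z^L$ with the Grassmannian of $n$-planes in $\R^L$. It is compact and has dimension $D=n+d+nd$. Take $t=10$ in case (a), and $t=2d+2$ in cases (b) and (c). Then $q=L+J$ and $J\geq L$.

\textbf{Step 1: The codimension of $\mathcal B$ exceeds $D$.} Choose $r=\lfloor D/(t+1)\rfloor+1$, so that $r(t+1)>D$ and $n-2r+2\geq n-2D/(t+1)$. By Lemma~\ref{lem:6.1}, it suffices to check that $n-2r+2\geq0$ and
\begin{equation}
\label{6.3}
s_{n-2r+2}\geq D+n-t.
\end{equation}
If $t=2d+2$, then $n-2r+2\geq(n-2d)/(2d+3)$. The left side of (\ref{6.3}) then grows quadratically in $n$ and the right side linearly, which settles (c). In case (b) it is enough that $(n-2)(n+3)\geq150(n-1)$, and this holds for $n\geq150$. In case (a) we have $n-2r+2\geq(7n-2)/11$, so it is enough that $(7n-2)(7n+9)\geq242(3n-9)$. This reads $(n-5)(49n-432)\geq0$, which holds unless $n=6,7,8$. For these three values $r=2$, and (\ref{6.3}) becomes $10\geq9$, $15\geq12$ and $21\geq15$.

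\textbf{Step 2: The torus.} Roll $\R^L$ along each of its $L$ coordinate directions. The result is a $2\pi\mathbb Z^L$-periodic isometric immersion $F_L\colon\R^L\to\R^{2L}$, and $U_y(F_L)$ is spanned by the squares of $dy_1,\dots,dy_L$. Continue with $F_j=\beta_{\omega_j}\circ F_{j-1}$ for $L<j\leq J$. Then $F=F_J$ is a periodic isometric immersion into $\R^q$.

For a linear injection $I\colon\R^n\to\R^L$, define
$$
\ell_j=dy_j\circ I\quad(j\leq L),\qquad\ell_j=\omega_j\cdot dF_{j-1}(y)\circ I\quad(L<j\leq J).
$$
By (\ref{6.1}), the pullback of $U_y(F)$ by $I$ is spanned by the squares of the $\ell_j$. The map $(y,I,(\omega_j))\mapsto(\ell_j)$ is a submersion. Indeed, the first $L$ covectors are the rows of $I$, while each later $\ell_j$ is a surjective linear function of $\omega_j$ and does not depend on the subsequent parameters.

Split $\mathcal B$ into finitely many $GL(n)$-invariant submanifolds. Their preimages are invariant under the action of $GL(n)$ on $I$. They therefore descend to submanifolds of codimension greater than $D$ in the product of $\mathcal P$ with the space of parameters $(\omega_j)$. Since $\dim\mathcal P=D$, their projections to the parameter space have measure zero. We fix $(\omega_j)$ outside these projections. Then, for every $y$ and every linear isometry $I$, the map $x\mapsto F(y+Ix)$ has a nonasymptotic covector at $0$. By compactness, its value of $\sigma^*$ at $0$ is at least some $c_1>0$ independent of $y$ and $I$.

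\textbf{Step 3: Composition.} We use the Nash--Kuiper theorem [\ref{N1},\ref{Kui}]: \textit{A closed Riemannian $n$-manifold that admits a smooth immersion into $\R^L$, $L>n$, admits an isometric immersion of class $C^1$ into $\R^L$.} By smoothing, for every $\tau>0$ we obtain a smooth $\Phi\colon M\to\R^L$ with $|g-d\Phi\cdot d\Phi|\leq\tau$. For small $\mu>0$ consider
$$
g_\mu=\mu^{-2}g,\qquad u=F(\Phi/\mu),\qquad\Omega=M.
$$
We measure all norms with $g_\mu$. In an orthonormal frame, $d\Phi/\mu$ is within $C\tau$ of a linear isometry, and its covariant derivatives of order $l\geq1$ are at most $C(\Phi,l)\mu^l$. So at each point the pair $(du,\nabla^2u)$ is within $C\tau+C(\Phi)\mu$ of the corresponding pair for one of the maps $F(y+Ix)$ in Step 2.

It follows that there are $B$ and $\tau_0>0$, depending only on $F$ and $k$, such that (i)--(iii) hold whenever $\tau\leq\tau_0$ and $\mu$ is sufficiently small depending on $\Phi$ and $g$. Since $F$ is isometric, $du\cdot du=\mu^{-2}d\Phi\cdot d\Phi$, and therefore
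$$
\|g_\mu-du\cdot du\|_{C^{80}}\leq\tau+C(\Phi)\mu.
$$
Choose first $\tau\leq\min(\tau_0,\ve_*/2)$, then $\Phi$, and finally $\mu$. Theorem~\ref{th:3.3} gives a smooth isometric immersion $\tilde u$ of $(M,g_\mu)$ into $\R^q$. The map $\mu\tilde u$ induces $g$.
\end{proof}

\section*{References}
\renewcommand{\labelenumi}{[\theenumi]}
\begin{enumerate}
\item\label{BGY} R. Bryant, P. Griffiths and D. Yang. Characteristics and existence of isometric embeddings. \emph{Duke Math. J.} 50 (1983).
\item\label{CHI} W. Cao, J. Hirsch and D. Inauen. A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent. arXiv:2503.13867.
\item\label{Car} \'E. Cartan. Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien. \emph{Ann. Soc. Polon. Math.} 6 (1927).
\item\label{DL} R. De Leo. Proof of a Gromov conjecture on the infinitesimal invertibility of the metric-inducing operators. \emph{Asian J. Math.} 23 (2019).
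\item\label{GY} J. Goodman and D. Yang. Local solvability of nonlinear partial differential equations of real principal type. Preprint, 1988.
\item\label{Gre} R. E. Greene. Isometric embeddings of Riemannian and pseudo-Riemannian manifolds. \emph{Mem. Amer. Math. Soc.} 97 (1970).
\item\label{G1} M. Gromov. \emph{Partial Differential Relations.} Springer, 1986.
\item\label{G2} M. Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.} 54 (2017).
\item\label{G3} M. Gromov. Isometric immersions with controlled curvatures. Preprint, 2022.
\item\label{GR} M. Gromov and V. Rokhlin. Embeddings and immersions in Riemannian geometry. \emph{Russian Math. Surveys} 25 (1970).
\item\label{Gun} M. G\"unther. Isometric embeddings of Riemannian manifolds. \emph{Proceedings of the International Congress of Mathematicians}, Kyoto, 1990.
\item\label{HK} Q. Han and M. Khuri. The linearized system for isometric embeddings and its characteristic variety. \emph{Adv. Math.} 230 (2012).
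\item\label{Har} D. Harutyunyan. Gaussian curvature as an identifier of shell rigidity. \emph{Arch. Ration. Mech. Anal.} 226 (2017).
\item\label{Jan} M. Janet. Sur la possibilit\'e de plonger un espace riemannien donn\'e dans un espace euclidien. \emph{Ann. Soc. Polon. Math.} 5 (1926).
\item\label{Kal} A. K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16 (1978).
\item\label{Kui} N. H. Kuiper. On $C^1$-isometric imbeddings I, II. \emph{Indag. Math.} 17 (1955).
\item\label{NM} G. Nakamura and Y. Maeda. Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces. \emph{Trans. Amer. Math. Soc.} 313 (1989).
\item\label{N1} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60 (1954).
\item\label{N2} J. Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} 63 (1956).
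\item\label{O1} OpenAI. Smooth isometric immersions of closed surfaces into Euclidean four-space. Preprint, github.com/openai/math, September 2026.
\item\label{O2} OpenAI. A smooth metric with no local isometric immersion into three-space. Preprint, github.com/openai/math, September 2026.
\item\label{Poz} E. G. Poznyak. Isometric immersions of two-dimensional Riemannian metrics in Euclidean space. \emph{Russian Math. Surveys} 28 (1973).
\item\label{TS} P. E. Tovstik and A. L. Smirnov. \emph{Asymptotic Methods in the Buckling Theory of Elastic Shells.} World Scientific, 2001.
\end{enumerate}

\end{document}
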